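\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
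\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\Pic}{\overline{\mathcal{P}}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\sEnd}{\mathcal{E}\mathit{nd}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\title{A Cohomological Hilb-vs-Quot Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kivinen--Trinh conjectured an identity between the virtual weight polynomials of the Hilbert schemes of a plane curve germ and those of the Quot schemes of its normalization. We prove, for every germ, that the weight-graded cohomology groups themselves are isomorphic, in each cohomological degree and compatibly with Springer actions. We also prove their stronger conjecture comparing the gap and perverse filtrations on the cohomology of the compactified Jacobian, and show that the gap spectral sequence degenerates. No purity hypothesis is needed. The proof attaches to each side a complex of modules over $\C[z,w]^{\otimes n}\rtimes S_n$, and shows that blowing down and adding a branch act on the two complexes by the same functors.
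\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $R=\C[\![x,y]\!]/(f)$ be a reduced plane curve germ, with normalization $S=\prod_{i=1}^b\C[\![\varpi_i]\!]$. We assume $x\nmid f$, so that $R$ is free of some rank $n$ over $\C[\![x]\!]$. Given a composition $\nu$ of $n$, write $\cH^\ell_\nu$, \emph{resp.}\ $\cQ^\ell_\nu$, for the projective variety of $R$-submodules $M$ of colength $\ell$ in $R$, \emph{resp.}\ $S$, equipped with a $y$-stable flag of type $\nu$ in $M/xM$. We drop $\nu$ when $\nu=(n)$.

The Hilb-vs-Quot conjecture and its parabolic form \cite[Conj.\ 1--2]{KT} assert that the generating series of virtual weight polynomials satisfy
\begin{equation}\label{eq:virtual}
\mathsf{Hilb}_\nu(\mathsf q,\mathsf t)=\mathsf{Quot}_\nu(\mathsf q,\mathsf q^{1/2}\mathsf t).
\end{equation}
Our first result lifts this identity of Euler characteristics to cohomology. Below, $\W$ is the weight filtration. A mixed Hodge structure is \emph{Hodge--Tate} if only types $(k,k)$ occur in it.

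\begin{mainthm}\label{thm:main}
For all $R$ and $\nu$, the cohomology of $\cH^\ell_\nu$ and $\cQ^\ell_\nu$ is Hodge--Tate, and
\[
\gr^\W_{2k}\rH^i(\cH_\nu^{c+k})\simeq\gr^\W_{2k}\rH^i(\cQ_\nu^{c})
\quad\text{for all }i,k,c.
\]
For $\nu=(1^n)$, these are isomorphisms of Springer representations of $S_n$.
\end{mainthm}

The alternating sum over $i$ gives \eqref{eq:virtual}. The theorem also shows that the Hilbert schemes of a germ all have pure cohomology if and only if its Quot schemes do.

\subsection{}
Kivinen--Trinh proved \eqref{eq:virtual} for $y^n=x^d$ when $n\le3$ and $d$ is coprime to $n$ \cite[\S1.6]{KT}. Kivinen recently treated all coprime pairs \cite{Ki26}. In these cases, affine pavings make \eqref{eq:virtual} equivalent to Theorem \ref{thm:main}. For more general germs, lattice counts and motivic classes have been studied in \cite{KTs,KO,Ob,MP}, but such invariants do not determine individual cohomology groups unless these are pure. The route through link homology used in \cite{KT} is not available in general, since Su has disproved both the Oblomkov--Rasmussen--Shende conjecture and its Quot version \cite{Su}.

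\subsection{}
Let $\Pic$ be the compactified Picard scheme of $R$, and $\Gamma\simeq\Z^b$ the group generated by the $\varpi_i$. The \emph{gap} of $M\in\Pic$ is $\dim(SM/M)$. Write $\Pic(c)$ and $\Pic_{\le c}$ for the loci where it equals $c$ and where it is at most $c$. With the indexing of \cite{Ki26}, set
\[
\mathsf Q^{>c}=\ker\bigl(\rH^*(\Pic/\Gamma)\to\rH^*(\Pic_{\le c}/\Gamma)\bigr)
\quad\text{and}\quad
\gr_{\mathsf Q}^c=\mathsf Q^{>c-1}/\mathsf Q^{>c}.
\]
The same cohomology carries the perverse filtration $\mathsf P$ of Maulik--Yun \cite{MY}, which we place in degrees $0$ through $2\delta$, where $\delta=\dim(S/R)$.

\begin{mainthm}\label{thm:perverse}
For every $R$, the cohomology of $\Pic/\Gamma$ is Hodge--Tate and surjects onto that of each $\Pic_{\le c}/\Gamma$. Moreover,
\[
\gr^{\mathsf P}_{c+k}\gr^\W_{2k}\rH^i(\Pic/\Gamma)
\simeq\gr_{\mathsf Q}^c\gr^\W_{2k}\rH^i(\Pic/\Gamma)
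\simeq\gr^\W_{2k}\rH^i_{\mathrm{cpt}}(\Pic(c)/\Gamma)
\quad\text{for all }i,k,c.
\]
\end{mainthm}

This proves \cite[Conj.\ 8.10]{KT} in full. Its unibranch case is attributed there to Yun. For $y^n=x^d$ with $n,d$ coprime, Kivinen proves more: the two filtrations are opposite \cite{Ki26}. We do not prove oppositeness for general germs, and our isomorphisms are not canonical.

Theorem \ref{thm:main} extends to nonreduced germs by approximation.

\begin{maincor}\label{cor:fat}
Let $f_1,\dots,f_b$ be the branches of $f$, and $a_1,\dots,a_b\ge1$. The unflagged case of Theorem \ref{thm:main} holds for the Hilbert schemes of $\prod_if_i^{a_i}=0$ and the Quot schemes of the $R$-module $\bigoplus_i\C[\![\varpi_i]\!]^{a_i}$.
\end{maincor}

This lifts the branchwise Hilb--Quot identity that Huang--Jiang--Oblomkov conjectured and proved for the node \cite{HJO1,HJO2}.

\subsection{}
We attach to the germ and the axis $x=0$ two complexes of modules over
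\[
A_n=\C[z_1,w_1,\dots,z_n,w_n]\rtimes S_n,
\]
one for each side. Theorem \ref{thm:modules} says that they are isomorphic. We first show that blowing down acts on both as the twist by $\cO(1)$ on the Hilbert scheme of the $(z,w)$-plane. This does not suffice for an induction, because a strict transform may be tangent to the exceptional curve, which is the new axis. So we add to the curve a universal branch of rank $m$, very close to the axis, and then forget the axis. On both sides, this operation has as its kernel the $m$th external power of the universal ideal sheaf. As $m\to\infty$, it remembers the isomorphism class of the complex.

\subsection{}
Several ingredients are adapted from earlier work. Induction on blowups with colored auxiliary branches is the strategy of Maulik's proof of the Oblomkov--Shende conjecture \cite{Ma}. The convolution algebras are Iwahori versions of Coulomb branch algebras \cite{BFN,BEF,We}, which were applied to Hilbert schemes of curves in \cite{GK}. The relation between $y\mapsto xy$ and $\cO(1)$, and its proof by reduction to rank two, appear in \cite{Ki20,BL,GKO}. Su uses related derived tensor products for link homology \cite{Su}. Section \ref{sec:generation} is a sheaf-theoretic analogue of the homogeneity theorems of Waldspurger and DeBacker \cite{DeB}, and our pavings follow \cite{GKM}. Proposition \ref{prop:axis} contains a form of Macdonald--Koornwinder duality. Lemma \ref{lem:kernel} uses the description of the diagonal by an Ext complex, as in \cite{Mar}; compare the universal ideal functors of \cite{KS}.

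\section{Sheaves on Categories of Lattices}

\subsection{}
In this section we define the two complexes. We run two theories in parallel, labeled Q and H, and a statement without a label applies to both. Tensor products are derived.

\subsection{}
For a scheme $T$ of finite type, let $\mathsf D(T)$ be the ind-completion of the bounded derived category of mixed Hodge modules. We use the $\infty$-categorical six operations of \cite{Tu}. For a general affine scheme, define $\mathsf D$ as the colimit over finite-type approximations along $!$-pullback, as in \cite{BKV}. Nilpotents play no role, so we describe strata by their points.

Let $\fX$ be a functor from $\C$-algebras to categories in which morphisms have an additive integer index. An object $\cG\in\mathsf D(\fX)$ assigns to each $\xi\in\fX(\Lambda)$ a $\Z$-graded object $\cG_\xi\in\mathsf D(\Spec\Lambda)$, compatibly with $!$-pullback and covariantly in $\xi$. A morphism of index $j$ raises the grading by $j$. We call this grading $\ell$. Then $\Hom$ takes values in $\ell$-graded objects of $\mathsf D(\mathrm{pt})$. We compose morphisms from left to right.

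Suppose that $Z_\xi$ is an ind-scheme of ind-finite presentation over $\Spec\Lambda$, compatible with base change, and that morphisms of $\fX$ act by closed embeddings. The direct images of the dualizing sheaves define an object $[Z]$, whose costalks are Borel--Moore chains.

Let $\langle\cS\rangle$ be the thick subcategory generated by $\cS$ under shifts of $\ell$ and tensor products with mixed Hodge structures. For $\phi:\fX'\to\fX$ and $\cS'\in\mathsf D(\fX')$, composition gives
\begin{equation}\label{eq:compose}
\Hom(\cS',\phi^!\cS)\otimes_{\End(\cS)}\Hom(\cS,\cG)\xrightarrow{\sim}\Hom(\cS',\phi^!\cG)
\quad\text{for }\cG\in\langle\cS\rangle,
\end{equation}
since this is clear for the generators.

\subsection{}
Let $L=\{x=0\}$, the \emph{axis}. An object of $\fX_n^{\rm Q}(\Lambda)$ is a $\Lambda[\![x,y]\!]$-module $E$, projective of rank $n$ over $\Lambda[\![x]\!]$, with $y$ nilpotent on $E/xE$. Morphisms are injections whose cokernel is finite projective over $\Lambda$.

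Put $K=E[1/x]$. An object of $\fX^{\rm H}_n(\Lambda)$ is such an $E$ together with a $\Lambda$-linear map $\lambda:K\to\Lambda$ that kills $E$. Morphisms are isomorphisms of the pairs $(K,\lambda)$. In both theories, the index is the relative colength of the lattices.

A $y$-stable lattice $M\subset K$ is \emph{admissible} if $M\subseteq E$ in theory Q, and if $\lambda(M)=0$ in theory H. A \emph{flag} is a decreasing chain of lattices $(M_i)_{i\in\Z}$ with quotients of rank one, $M_{i+n}=xM_i$, and $yM_i\subseteq M_{i+1}$. It is admissible if $M_0$ is. Set
\[
\cS_n=[\text{admissible flags}]\quad\text{and}\quad\bar\cS_n=[\text{admissible lattices}],
\]
graded by the colength of $M_0$, \emph{resp.}\ $M$, relative to $E$. These definitions depend on $L$ but not on the coordinates.

Let $\fY_n$ be the groupoid of flags, with a functional killing $M_0$ in theory H. The ind-schemes of admissible flags are ind-proper, and they are the comma fibers of $\fY_n\to\fX_n$. By base change, pushforward along them is left adjoint to restriction. Hence
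\begin{equation}\label{eq:yoneda}
\Hom(\cS_n,\cG)=\Hom(\omega_{\fY_n},\cG|_{\fY_n}).
\end{equation}
Let $I$ be the standard Iwahori subgroup, $T$ its diagonal torus, and $\fn$ the Lie algebra of its pro-unipotent radical. Then $\fY_n=\fa/I$, where $\fa=\fn$ in theory Q and $\fa=\fn\times(K/E)^*$ in theory H. So for finitely presented $Z$, the complex $\Hom(\cS_n,[Z])$ computes the $T$-equivariant Borel--Moore homology of $Z|_\fa$. Here degrees, Hodge types and dimensions are measured relative to $\fa$, at any sufficiently large finite level.

Springer theory for $(M/xM,y)$ gives an action of $S_n$ on $\cS_n$, whose $S_\nu$-invariants correspond to flags of type $\nu$ \cite{BM}, \cite[\S3]{KT}. In particular, $\bar\cS_n=\cS_n\mathbf e$, where $\mathbf e$ is the symmetrizer. Every simple equivariant perverse sheaf on the nilpotent cone $\mathcal N$ is a summand of the Springer sheaf, so:

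\begin{lem}\label{lem:springer}
If a bounded constructible complex on $\mathcal N/\mathrm{GL}_n$ is $!$-pulled back to admissible lattices and then pushed to $\fX_n$, the result lies in $\langle\cS_n\rangle$.
\end{lem}

\subsection{}
Let $q$ be the origin or a point infinitely near to it, lying on exactly one component $L_q$ of the total transform of $L$. A \emph{probe} of rank $m$ at $q$ consists of an integer $m\ge1$ and a smooth germ $C_q$ through $q$, transverse to $L_q$. Its category is $\fX_m$, formed for the surface germ at $q$ with axis $L_q$. An ordinary branch has rank $1$. Its category is the analogue of $\fX_1$ for modules over its normalization $\C[\![\varpi]\!]$, with no second operator.

A \emph{configuration} $C$ is a nonempty finite set of branches and probes with two properties. First, the union $|C|$ of the branches and the images of the $C_q$ is reduced and does not contain $L$. Second, near each $q$, the total transform of $|C|\cup L$ is $L_q\cup C_q$.

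Let $\fX_C$ be the product of the categories of the members, and $\cS_C$ the external product of their sheaves $\cS$. Restriction of scalars and direct sum define $\phi_C:\fX_C\to\fX_n$ for some $n$. Put
\[
N(C)=\Hom(\cS_C,\phi_C^!\cS_n)\quad\text{and}\quad\bar N(C)=\Hom(\cS_C,\phi_C^!\bar\cS_n)=N(C)\mathbf e.
\]
Admissible lattices are just certain $\C[\![x,y]\!]$-submodules of $K$, so $\bar N(C)$ does not depend on the axis.

\subsection{}
To all such complexes we apply the exact tensor functor that sends a mixed Hodge structure to its complexified $\gr^\W$, graded by Hodge type. A class of grading $\ell$, homological degree $i$ and type $(-k,-k')$ is given the new homological degree $i-2k$ and the \emph{bidegree}
\begin{equation}\label{eq:bidegree}
(\ell,-k)\text{ in theory Q},\qquad(\ell-k,-k)\text{ in theory H}.
\end{equation}
We keep $k-k'$ as an extra grading. A complex is \emph{bounded} if its total cohomology is finite-dimensional in each bidegree and supported in a translate of $\Z_{\ge0}^2$. We write $\sim$ for isomorphism up to a shift of bidegree.

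\begin{lem}\label{lem:bounded}
$N(C)$ is bounded. It is the colimit of the equivariant Borel--Moore chains of finitely presented closed pieces of the space of admissible flags, and the K\"unneth formula holds for these complexes.
\end{lem}

\begin{proof}
Consider one blowup, in coordinates where $y/x$ is integral on $K$. By Cayley--Hamilton, any $y$-stable lattice $M$ has bounded colength in the $(y/x)$-stable lattice $\sum_{j<n}(y/x)^jM$. The latter splits over the points of the exceptional curve. Iterating, we find that $M$ has uniformly bounded colength in a direct sum of stable lattices for the members of $C$. For each member, the stable lattices in one Schubert cell form a family of relative dimension $0$ over the space of operators. So if admissibility is ignored, the family of flags has relative dimension at most some constant $a$.

In theory Q, each $\ell\ge0$ contributes a finitely presented space, and $k\le a$. In theory H, filter by $j=\dim(M_0+E)/E$, and note that $j\ge\max(0,-\ell)$. For fixed $(\ell,j)$, the stratum is finitely presented, and admissibility imposes $j$ independent linear conditions on $\lambda$. So its classes have $i\le2(a-j)$ and $k\le a-j$. This gives boundedness. It also shows that the filtration stabilizes in each $(\ell,i)$, so that its colimit commutes with passage to equivariant chains and with external products.
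\end{proof}

\subsection{}\label{subsec:algebra}
Write $\rH_T^*(\mathrm{pt})=\C[u]=\C[u_1,\dots,u_n]$. Index the $T$-fixed points of the affine flag variety $\mathrm{Fl}$ by the elements $v=z^\mu\sigma$ of $\Z^n\rtimes S_n$, where $z^\mu$ stands for $\mathrm{diag}(x^{\mu_i})$. Call $v$ \emph{positive} if $\mu\ge0$. Localization embeds the nil-Hecke ring $\rH^T_*(\mathrm{Fl})$ in
\[
\KK=\C(u)[z_1^{\pm1},\dots,z_n^{\pm1}]\rtimes S_n.
\]
Composition of our morphisms is convolution. Pushforward along $Z|_\fa\subseteq\fa\times\mathrm{Fl}$ carries it to the product in $\KK$, as one sees by restricting to $y=0$, $\lambda=0$; compare \cite[\S5]{BFN}. The next computation is known \cite{BEF,We}, but we need its proof.

\begin{prop}\label{prop:algebra}
$\End(\cS_n)\simeq A_n$, in homological degree $0$, where $u_i=w_i$ in theory Q and $u_i=z_iw_i$ in theory H. In both, $z_i$ and $w_i$ have bidegrees $(1,0)$ and $(0,1)$.
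\end{prop}

\begin{proof}
The part of $Z|_\fa$ over the Schubert cell of $v$ is a vector bundle. In theory Q only positive $v$ occur. So the classes of the closures form a $\C[u]$-basis, in new homological degree $0$, whose image in $\KK$ is triangular for the Bruhat order. The tangent weights of the cell cancel those of $\fn/(\fn\cap v\fn v^{-1})$. Thus the leading coefficient is $\pm1$ in theory Q and $\pm\prod_iu_i^{\max(0,-\mu_i)}$ in theory H.

A simple reflection $s_i\in S_n$ gives the class $\pm(1-s_i)$, and the shift $M_\bullet\mapsto M_{\bullet+1}$ gives $z_1$ times an $n$-cycle. In theory H, the inverse shift gives some $\pm u_iz_i^{-1}$ times an $n$-cycle. Together with the $u_i$, these generate $A_n$. Since $A_n$ already realizes all the leading coefficients, it is the whole image.
\end{proof}

The generators are Chern classes and fundamental classes of intrinsically defined loci, so the isomorphism is independent of coordinates. The same proof gives $A_1$ for an ordinary branch. Thus $N(C)$ is a complex of bigraded $(A_C,A_n)$-bimodules, where $A_C$ is the tensor product of the algebras of the members.

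\section{Generation}\label{sec:generation}

\subsection{}\label{subsec:situations}
The goal of this section is to verify the hypothesis of \eqref{eq:compose} for two maps $\phi$.
\begin{enumerate}
\item[(a)] For distinct scalars $c_\alpha$, the map $\prod_\alpha\fX_{n_\alpha}\to\fX_{\sum n_\alpha}$ given by $y=x(c_\alpha+y_\alpha)$ on the $\alpha$th summand.
\item[(b)] For $d>n$, the map $\fX_n\times\fX_m\to\fX_{n+dm}$ that leaves the first summand unchanged and is given by $x=y^d(1+y')$ on the second. The second factor has coordinates $(y,y')$ and axis $y=0$.
\end{enumerate}

\begin{prop}\label{prop:generation}
In both cases, $\phi^!\cS$ and $\phi^!\bar\cS$ lie in $\langle\boxtimes\,\cS\rangle$, where the external product runs over the factors of the source.
\end{prop}

Let $h$ be the rank of the target. Put $r=1$ in (a) and $r=1/d$ in (b), so that all eigenvalues of $y$ have valuation at least $r$. Call a rational number \emph{critical} if its denominator is at most $h$. Both $0$ and $r$ are critical.

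An \emph{$s$-filtration} is a decreasing, left-continuous family of lattices $(M_a)_{a\in\RR}$ with $xM_a=M_{a+1}$ and $yM_a\subseteq M_{a+s}$. We identify graded pieces through $x$, so that $\gr M=\bigoplus_{a\in\RR/\Z}M_a/M_{>a}$ has dimension $h$. On it, $y$ acts with degree $s$, and nilpotently if $s<r$. For rational $s$, it is a sum of representations of cyclic quivers. We will move $s$ from $0$ to $r$.

\subsection{Proof of Proposition \ref{prop:generation} in Theory Q}
For $0\le s\le r$, a $y$-stable lattice $M$ generates an $s$-filtration
\[
M^s_a=\sum_{j\ge0}x^{\lceil a-js\rceil}y^jM.
\]
By Cayley--Hamilton, the terms with $j<h$ suffice. Call $M$ \emph{$s$-saturated} if $M_0^s=M$, and call the isomorphism class of $(\gr M^s,y)$ its \emph{$s$-type}. Since $E$ is $r$-saturated, $M\subseteq E$ if and only if $M_0^s\subseteq E$.

Let $\cT_s$ be generated by the sheaves $[Z]$, where $Z$ is the locus of admissible $s$-saturated lattices of one $s$-type. There are finitely many types, and their automorphism groups are connected. So any bounded constructible complex on the classifying stack of a type is built from constant ones. In particular, $\phi^!\cS$ and $\phi^!\bar\cS$ lie in $\cT_0$.

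Let $s<s'\le r$ be consecutive critical numbers. We claim that $\cT_s\subseteq\cT_{s'}$. For $s$-saturated $M$, put $M'=M_0^{s'}$ and $V'=\gr M^{s'}$, and let $U\subseteq V'_0$ be the image of $M$. For $0<j<h$ and $i\in\Z$, the inequalities $i+js\ge0$ and $i+js'>0$ are equivalent. Therefore $M\mapsto(M',U)$ is a bijection onto the pairs in which $M'$ is $s'$-saturated and $U$ generates $V'$ under $y$. Its inverse takes the preimage of $U$ in $M'$.

The numbers $d_j=\dim\gr_{j\sigma}M^\sigma$, for $0\le j<h$, do not depend on $\sigma\in(s,s')$. Put $V=\gr M^s$. Letting $\sigma$ approach the two endpoints gives
\[
\dim\frac{y^jV}{y^{j+1}V}=d_j=\dim\frac{U+yU+\dots+y^jU}{U+yU+\dots+y^{j-1}U}.
\]
Since $V$ is nilpotent and generated in degree $0$, the $d_j$ determine its isomorphism class. Hence $(V',U)$ determines the $s$-type of $M$.

Now stratify the locus of one $s$-type by $\dim(M'/M)$ and the $s'$-type of $M'$. There are finitely many pieces. Each fibers over the locus of one $s'$-type, and the fibration is pulled back from a variety of subspaces $U$ over $B\mathrm{Aut}(V')$. Excision proves the claim.

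By Hensel's lemma for $y/x$ in (a) and for $y^d/x$ in (b), an $r$-saturated lattice is a direct sum of lattices for the factors of the source, and conversely. Its $r$-type amounts to their Jordan types. For the first factor in (b), this is the computation of the $d_j$ in rank $n$, since $0<1/d<1/n$. Lemma \ref{lem:springer} finishes the proof.\qed

\subsection{}
In theory H, the graded space also carries a functional. We need a resolution of the corresponding orbit closures. For $e=1$, compare \cite{AH}.

\begin{lem}\label{lem:orbit}
Let $V$ be a finite-dimensional $\Z/e$-graded space and $G$ its group of graded automorphisms. Then $G$ has finitely many orbits, with connected stabilizers, on pairs $(Y,\xi)$ where $Y$ is nilpotent of degree $1$ and $\xi\in V_0$. For each orbit $O$, there is a cocharacter of $G$ with the following property. If $P$ is its nonnegative parabolic, and $U$ is the space of pairs with $Y$ of weight $\ge1$ and $\xi$ of weight $\ge0$, then $G\times_PU$ maps onto $\overline O$, isomorphically over $O$.
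\end{lem}

\begin{proof}
Fix $(Y,\xi)\in O$ and a homogeneous Jordan basis for $Y$. Give a basis vector the position $(a,b)$ if $a$ vectors precede it in its chain and the chain has length $a+b$. Write $(a',b')\succeq(a,b)$ if $a'\ge a$ and $b'\le b$. This is exactly the condition for a map of chains to take the second vector to the first. Such maps span the centralizer of $Y$.

Let $\mathfrak z$ be the degree-$0$ part of the centralizer. It contains $Y^e$ and the projectors onto the chains, so $\mathfrak z\xi$ is spanned by basis vectors. Let $\Omega\subset\Z^2$ be the upper set generated by their positions and the half-plane $b\le0$. A basis vector of $V_0$ lies in $\mathfrak z\xi$ if and only if its position lies in $\Omega$. Give position $(a,b)$ the weight
\[
\max\{j\in\Z\mid(a-j,b+j)\in\Omega\}.
\]
Then $Y$ has weight $1$, its whole centralizer has nonnegative weights, and $\mathfrak z\xi$ is the nonnegative part of $V_0$.

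By the trace pairing, the absence of negative weights in the centralizer implies that $[\mathrm{Lie}\,P,Y]$ contains every degree-$1$ map of weight $\ge1$. Since $\mathfrak z\subseteq\mathrm{Lie}\,P$, the $P$-orbit of $(Y,\xi)$ is open in $U$, and $P$ contains the stabilizer. So $G\times_PU$ has a dense orbit that maps isomorphically to $O$. Its complement has smaller dimension, and therefore maps outside $O$.

Finally, given $Y$, the orbit is determined by the coordinate subspace $\mathfrak z\xi$, and the stabilizer is open in an affine space.
\end{proof}

\subsection{Proof of Proposition \ref{prop:generation} in Theory H}
For $\beta\in\RR^h$, let $Z_{\beta,s}$ be the ind-scheme of $s$-filtrations with jumps $\beta_i+\Z$ and $\lambda(M_{>0})=0$. It maps to the finite-type stack of triples $(\gr M,y,\lambda|_{\gr_0M})$. Let $\cT_s$ now be generated by the objects obtained by $!$-pulling back bounded constructible complexes from these stacks and pushing forward, for all $\beta$. Again, $\phi^!\cS$ and $\phi^!\bar\cS$ lie in $\cT_0$. We make two observations.

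(i) \emph{If $s<\sigma<s'$, with $s,s'$ consecutive critical numbers, then $[Z_{\beta,\sigma}]$ lies in both $\cT_s$ and $\cT_{s'}$.}

Indeed, $Z_{\beta,\sigma}$ depends only on the face containing $(\beta,\sigma)$ in the hyperplane arrangement
\[
\beta_i\in\Z,\qquad\beta_i-\beta_j\in\Z\ \ (i\ne j),\qquad\beta_i-\beta_j-\sigma\in\Z.
\]
The faces are bounded. At a vertex, some simple cycle of these equations determines $\sigma$. At most $h$ equations in the cycle involve $\sigma$, so $\sigma$ is critical there. Hence the closure of our face meets both levels $s$ and $s'$. Move $(\beta,\sigma)$ within the face until it is close to a point at either level. A point of $Z_{\beta,\sigma}$ is then a filtration at that level together with a filtration of its graded space, subject to conditions on the graded triple alone. This proves (i).

(ii) \emph{If $s$ is rational and $y$ is nilpotent on the graded spaces at level $s$, then $\cT_s$ lies in the category generated by sheaves $[Z_{\beta',s+\varepsilon}]$ with $\varepsilon>0$ small.}

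To see this, apply Lemma \ref{lem:orbit} to each cyclic quiver in the dual of $\gr M$, with $\xi$ equal to $\lambda$ or $0$. By induction on orbits, the direct images from the resolutions generate all bounded constructible complexes on the nilpotent locus. Each resolution pulls back to $Z_{\beta',s+\varepsilon}$, where $\beta'$ is $\beta$ perturbed by $\varepsilon$ times the cocharacter.

Together, (i) and (ii) give $\cT_0\subseteq\cT_r$. By Hensel's lemma, an $r$-filtration splits over the factors of the source, and so does its graded triple. As there are finitely many orbits, with connected stabilizers, $\cT_r$ is generated by external products. On each factor in (a), and on the second factor in (b), an $r$-filtration is a $0$-filtration in the coordinates of that factor, after rescaling the indices. On the first factor in (b), the eigenvalues of $y$ have valuation at least $1/n>r$. There, (ii) and then (i), in rank $n$, give $\cT_r\subseteq\cT_0$.

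It remains to show that $\cT_0\subseteq\langle\cS\rangle$ on a single factor. The cocharacters in (ii) are integral. So at $s=0$, the generators produced there parametrize periodic partial flags on whose graded pieces $y$ vanishes, with $\lambda$ killing one specified lattice. Lemma \ref{lem:springer} applies to these.\qed

\section{Blowing Up}

\subsection{}
In this section we compute the bimodule attached to case (a). Let $\HH_n$ be the Hilbert scheme of $n$ points in $\Aff^2=\Spec\C[z,w]$. Sheaves on it are equivariant for the scaling torus. We recall the following from \cite{H1,H2,BKR}. The isospectral Hilbert scheme is normal, and finite flat over $\HH_n$. The direct image $\sP$ of its structure sheaf satisfies $\mathrm R\Gamma(\sEnd\,\sP)=A_n$ and induces a derived equivalence with $A_n$-modules. Consequently, if $\cO(1)$ is the determinant of the tautological bundle, the bimodules
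\[
\nabla_n^d=\mathrm R\Gamma(\HH_n,\sEnd(\sP)\otimes\cO(d))
\]
satisfy $\nabla_n^d\otimes_{A_n}\nabla_n^{d'}\simeq\nabla_n^{d+d'}$ for all integers $d,d'$. We write $\nabla^d_nN$ for $\nabla_n^d\otimes_{A_n}N$.

Let $u$ be the function $w$ in theory Q and $zw$ in theory H. Let $\cD$ be the zero divisor of the section $1\wedge u\wedge\dots\wedge u^{n-1}$ of $\cO(1)$. Put
\[
B_n^{(d)}=\rH^0(\HH_n,\sEnd(\sP)(d\cD))\subset\KK.
\]
The fibers of $(u_1,\dots,u_n)$ on the isospectral Hilbert scheme have dimension at most $n$, because punctual Hilbert schemes of length $j$ have dimension $j-1$. So no divisor maps into codimension two. By normality,
\begin{equation}\label{eq:hartogs}
B_n^{(d)}\text{ is the intersection of its localizations at the height-one primes of }\C[u],
\end{equation}
where $\C[u]$ acts on the left.

\begin{prop}\label{prop:blowup}
In case (a), with $n=\sum n_\alpha$, we have $\Hom(\boxtimes_\alpha\cS_{n_\alpha},\phi^!\cS_n)\simeq B_n^{(1)}$ as $(\bigotimes_\alpha A_{n_\alpha},A_n)$-bimodules. The concatenation of the given flags has class $1$. For $d\ge1$, multiplication identifies the $d$th tensor power of $B^{(1)}_n$ with $B^{(d)}_n$, and $B_n^{(d)}\sim\nabla_n^d$.
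\end{prop}

\begin{proof}
Let $c$ be the diagonal matrix in which $c_\alpha$ occurs $n_\alpha$ times. By Hensel's lemma, the product of the stacks $\fn_\alpha/I_\alpha$ is $(c+\fn)/I$. So we may let $y$ range over $x(c+\fn)$.

Since $xc\in v\fn v^{-1}$ for every $v$, the part of the space of flags over each Schubert cell is an affine bundle. This remains true when $c$ varies over all diagonal matrices. The closure classes in this family restrict to a $\C[u]$-basis for each $c$, whose image in $\KK$ is triangular and independent of $c$. So our bimodule sits in homological degree $0$, and embeds in $\KK$ with an image $B$ independent of $c$. Taking $c=0$ shows that $B$ is an $A_n$-bimodule containing $1$.

For $i<j$, put $\eta=u_i-u_j$ and $\zeta=z_i-z_j$. Let $W_{ij}$ be the infinite dihedral group generated by $s_{ij}$ and $z_i/z_j$. The roots of $\fn/x\fn$ with finite part $\pm\eta$ are its two simple roots. An element $v$ inverts neither of them if it is minimal in $W_{ij}v$, and exactly one otherwise. Hence the leading coefficient of $B$ at $v$ is, up to sign, that of $A_n$ divided by
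\[
\prod_{i<j\,:\,v\text{ not minimal in }W_{ij}v}(u_i-u_j).
\]
So $B$, $A_n$ and $B_n^{(1)}$ agree at every height-one prime other than the primes $(\eta)$. We claim that
\begin{equation}\label{eq:ranktwo}
B_{(\eta)}=\bigl(\eta^{-1}(\eta A_n+\zeta A_n+(1-s_{ij})A_n)\bigr)_{(\eta)}.
\end{equation}
Since $y$ kills $E/xE$, all finite flags are allowed. Thus $B$ contains the Demazure operators and their conjugates $\partial=\eta^{-1}(1-s_{ij})$. It also contains $z_i\partial-\partial z_j=\zeta/\eta$. This proves $\supseteq$.

In theory Q, compare lengths modulo $A_n$ in each degree $\ell$. On the left, the length is the number of positive $v$ that are not minimal in their cosets. On the right, it is the dimension of the span of the elements $\zeta v$ and $(1-s_{ij})v$, for positive $v$, in the group algebra. That span consists of the combinations of positive elements whose coefficients sum to zero on each coset. A coset that contains a positive element has a positive minimum, so the lengths agree. In theory H, the $u_i$ are units at $(\eta)$, so the leading coefficients show that we may drop the condition on $\lambda$. Both sides are then obtained from theory Q by inverting $z_1\cdots z_n$. This proves \eqref{eq:ranktwo}.

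At $(\eta)$, the isospectral Hilbert scheme is the blowup of $(\zeta,\eta)$, and $\cD$ is given by the homogeneous coordinate $\eta$. For $n=2$, we have $\sP=\cO\oplus\cO(1)$. The sections of $\sP(\cD)$ and $\sP(\cD)\otimes\cO(-1)$ give the fractional ideals $\eta^{-1}(\zeta,\eta)$ and $\eta^{-1}(1)$. These are the products of the right side of \eqref{eq:ranktwo} with $1+s_{12}$ and $1-s_{12}$. For general $n$, the localization is induced from this one. By freeness and \eqref{eq:hartogs}, we get $B=B^{(1)}_n$.

By \eqref{eq:compose} and Proposition \ref{prop:generation}, $B^{\otimes d}$ is the bimodule for the substitution $y\mapsto x^dy$. Schubert cells show that it too sits in degree $0$ and is free over $\C[u]$. Invert the symmetric polynomials in $u$ that lie outside a given height-one prime. The Hilbert--Chow fibers are then points or lines on which $\sEnd(\sP)(d\cD)$ has nonnegative degrees, so its higher cohomology vanishes. Thus $B^{\otimes d}\to B_n^{(d)}$ is an isomorphism at each height-one prime, hence an isomorphism. Serre vanishing gives $B^{\otimes d}\sim\nabla_n^d$ for all large $d$. Two consecutive values give $B\sim\nabla_n$.
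\end{proof}

\subsection{}
Suppose that $|C|$ is not tangent to the axis and that $C$ is not a probe at the origin. Blowing up splits $C$ into configurations $C_\alpha$, each with the exceptional curve as axis. From \eqref{eq:compose}, Lemma \ref{lem:bounded}, and Propositions \ref{prop:generation} and \ref{prop:blowup}, we obtain
\begin{equation}\label{eq:blowup}
N(C)\sim\bigl(\boxtimes_\alpha N(C_\alpha)\bigr)\otimes_{\bigotimes_\alpha A_{n_\alpha}}\nabla_n.
\end{equation}

\section{The Axis as a Branch}

\subsection{}
Here we compute the module attached to case (b), and show that it loses no information as $m\to\infty$. Let $\cI_j$ be the universal ideal on $\HH_n\times(\Aff^2)^m$ in the $j$th copy of $\Aff^2$. Define complexes of left $A_n\otimes A_m$-modules
\[
G^d_{n,m}=\Hom(\cS_n\boxtimes\cS_m,\phi^!\bar\cS_{n+dm}),\qquad
F_{n,m}=\mathrm R\Gamma(\HH_n\times(\Aff^2)^m,\sP\otimes\cI_1\otimes\dots\otimes\cI_m).
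\]

\begin{prop}\label{prop:axis}
For all $d>n$, we have $G^d_{n,m}\sim\nabla_m^dF_{n,m}$.
\end{prop}

\begin{proof}
Let $J=\nabla_{n+m}\mathbf e$. Consider the configuration made of the probe of rank $m$ in (b) and a probe of rank $n$ at the point $y/x=0$ of the first exceptional curve. By \eqref{eq:compose}, its complex $\bar N$ is $\nabla_nG^d_{n,m}$ up to shift. Using a generic axis and \eqref{eq:blowup} instead gives $\nabla_m^{d-1}J$. So in both theories,
\begin{equation}\label{eq:GJ}
G^d_{n,m}\sim\nabla_n^{-1}\nabla_m^{d-1}J.
\end{equation}
We will show that $G^d_{n,m}\sim\nabla_m^dF_{m,n}$ in theory Q for $d\gg0$. By \eqref{eq:GJ}, this gives $J\sim\nabla_n\nabla_mF_{m,n}$. Exchanging $n$ and $m$ gives $J\sim\nabla_n\nabla_mF_{n,m}$, and then \eqref{eq:GJ} proves the proposition in both theories.

\emph{Freeness.} Write $G=G^d_{n,m}$, and use primes for the variables of $A_m$. Choose coordinates $(\varpi,\tau)$ on the second factor with $x=\varpi^d$ and $y=\varpi(1+\tau)$. Give $x$ weight $1$ and $\varpi$ weight $r=1/d$. Give the standard basis vectors of the two summands of $E=\C[\![x]\!]^n\oplus\C[\![\varpi]\!]^m$ the weights $\varepsilon+(i-1)/n$ and $(j-1)/dm$, where $\varepsilon>0$ is small and irrational.

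This grades $\fg=\End_{\C(\!(x)\!)}(K)$, and $1+\fg_{>0}$ is the pro-unipotent radical of an Iwahori subgroup that preserves $E$. The operator $y_0=0\oplus\varpi$ is semisimple of weight $r$. Its centralizer is $\fg'=\mathfrak{gl}_n(\!(x)\!)\oplus\mathfrak{gl}_m(\!(\varpi)\!)$. Let $T$ be the torus of rank $n+m$. Since $1/n>r$, we have
\[
\fY_n\times\fY_m=(y_0+\fg'_{>r})/T(1+\fg'_{>0})\simeq(y_0+\fg_{>r})/T(1+\fg_{>0}).
\]
The last isomorphism follows by successive approximation, because $\mathrm{ad}(y_0)$ is invertible on $\fg/\fg'$. Each orbit of $1+\fg_{>0}$ on sublattices of $E$ is a $T$-stable affine space. Over it, the operators in $y_0+\fg_{>r}$ that preserve the lattice form an affine bundle or the empty set. So $G$ sits in homological degree $0$ and is free over $\C[u,u']$.

\emph{Localization.} The inclusion of the lattices that split over the two factors gives a module map $\C[z,u,z',u']\to G$. At a height-one prime $\fp$ of $\C[u,u']$, the localization theorem lets us pass to fixed loci. We use the subtorus defined by $\fp$ if $\fp$ is generated by a difference of two variables, and $T$ otherwise. Both the operators and the lattices then split over the weight spaces. Each summand of rank one is the ring of a smooth curve, so it contributes a polynomial ring in two variables.

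Thus $G$ is a fractional ideal containing $1$, and its localizations are computed in total rank two:
\begin{itemize}
\item At $u_i-u_j$, it is the unit ideal, since all fixed lattices split over the two factors.
\item At $\eta=u'_i-u'_j$, it is $B_2^{(d)}\mathbf e=\eta^{-d}(z_i'-z_j',\eta)^d$, by $d$ applications of Proposition \ref{prop:blowup}.
\item At $\eta=u_i-u'_j$, it is $B_2^{(1)}\mathbf e=\eta^{-1}(z_i-z'_j,\eta)$, by the proof of \eqref{eq:GJ} for $n=m=1$.
\end{itemize}
These identifications send the class of $E$ to $1$. At all other $\fp$, we get the unit ideal.

By freeness and \eqref{eq:hartogs}, multiplication by $\prod_{i,j}(u_i-u_j')$ identifies $G$ with the sections of $\sP(d\cD)$ on $\HH_m\times(\Aff^2)^n$ that vanish generically on each of the $n$ universal subschemes. These subschemes are flat over $\HH_m\times(\Aff^2)^{n-1}$, so generic vanishing implies vanishing. Flatness over $\HH_m$ also gives $\bigcap_i\cI_i=\bigotimes_i\cI_i$. For $d\gg0$, Serre vanishing now gives $G\sim\nabla_m^dF_{m,n}$.
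\end{proof}

\subsection{}
Let $O=\C[z,w]$ and $\bar O=O/\C$. The \emph{total degree} is the sum of the entries of the bidegree. Let $F^\vee_{n,m}$ be the complex of right modules defined like $F_{n,m}$, but from the derived dual of $\sP\otimes\bigotimes_j\cI_j$.

\begin{lem}\label{lem:kernel}
Fix $n$. Up to shifts of bidegree and homological degree that are independent of $m$, there is a map of $A_n$-bimodules
\[
A_n\otimes\Sym^mO\to F_{n,m}^\vee\otimes_{A_m}F_{n,m}
\]
whose cone lies in total degrees $\ge m-a$, for a constant $a$ depending only on $n$.
\end{lem}

\begin{proof}
Let $\cE$ and $\cE_0$ be the complexes on $\HH_n\times\HH_n$ whose fibers at a pair of ideals $(\cI,\cI')$ are $\mathrm{RHom}_{\Aff^2}(\cI',\cI)$ and $\mathrm{RHom}_{\mathbb P^2}(\cI',\cI)$. By the K\"unneth formula, the target is
\[
\mathrm R\Gamma(\HH_n\times\HH_n,(\sP\boxtimes\sP^\vee)\otimes\Sym^m\cE).
\]
Both ideals are trivial near the line at infinity, so there is a triangle $\cE_0\to\cE\to\bar O\otimes\cO$.

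Let $\Delta$ be the diagonal. A map from the derived dual $\cO_\Delta^\vee$ to a complex is the same as a section of the derived restriction of that complex to $\Delta$. Scalar multiplication maps the triangle $\C\to O\to\bar O$ to the restriction of the triangle above. Taking symmetric powers gives a filtered map
\[
\cO_\Delta^\vee\otimes\Sym^mO\to\Sym^m\cE.
\]
Its graded pieces are the maps $\iota_j:\cO_\Delta^\vee\to\Sym^j\cE_0$ defined by $\mathrm{id}^j$, tensored with $\Sym^{m-j}\bar O$.

We claim that $\iota_j$ is an isomorphism for $j\ge2n$. On $\mathbb P^2$, we have $\mathrm{Ext}^2(\cI',\cI)=0$ and $\chi(\cI',\cI)=1-2n$. Off the diagonal, $\cE_0$ is therefore a bundle of rank $2n-1$ in degree $1$, and $\Sym^j\cE_0=0$. Near a point of the diagonal, $\cE_0\simeq[\cO\to\cO^{2n}]$. The differential vanishes on $\Delta$, and its normal derivative is the Kodaira--Spencer isomorphism. So $\Sym^j\cE_0$ is the full Koszul complex of equations for $\Delta$, up to nonzero scalars in the differentials. This complex is $\cO_\Delta^\vee$. The map $\iota_j$ is a unit because $\mathrm{id}^j$ generates the degree-$0$ cohomology of the restriction to $\Delta$.

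The remaining cones are finitely many fixed coherent complexes, tensored with the spaces $\Sym^{m-j}\bar O$ for $j<2n$. These spaces lie in total degrees $>m-2n$. Finally, $\cO_\Delta^\vee$ is $\cO_\Delta[-2n]$ up to a character, since $\HH_n$ is symplectic, and $\cO_\Delta$ gives the bimodule $A_n$.
\end{proof}

\begin{prop}\label{prop:reflect}
Let $N_1,N_2$ be bounded complexes of $(A_C,A_n)$-bimodules. Suppose that for all $m\ge1$,
\[
N_1\otimes_{A_n}F_{n,m}\sim N_2\otimes_{A_n}F_{n,m}
\]
as complexes of $A_C\otimes A_m$-modules. Then $N_1\sim N_2$. In particular, a bounded complex killed by all the $F_{n,m}$ is zero.
\end{prop}

\begin{proof}
Apply $F^\vee_{n,m}\otimes_{A_m}-$. By Lemma \ref{lem:kernel}, the two results agree with $N_i\otimes\Sym\bar O$ in a range of total degrees that grows with $m$. So if one $N_i$ vanishes, both do. Otherwise, comparison of the lowest nonzero total degrees, with their bigradings, shows that the shift is independent of $m$ for $m\gg0$. We may take it to be zero.

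The algebra $A_C\otimes A_n^{\rm op}$ is nonnegatively graded and semisimple in degree $0$. So a bounded complex $N$ has a minimal projective model with finitely many generators in each total degree. Let $N^{\le t}$ be the perfect subcomplex generated in total degrees $\le t$. It is functorial in $N$, and it is unchanged by maps that are quasi-isomorphisms in total degrees $\le t$. Thus
\[
(N_1\otimes\Sym\bar O)^{\le t}\simeq(N_2\otimes\Sym\bar O)^{\le t}\quad\text{for all }t.
\]
Each side is the direct sum of $N_i^{\le t}$ and finitely many shifts of the $N_i^{\le t'}$ with $t'<t$, with multiplicities independent of $i$. Graded perfect complexes form a Krull--Schmidt category. By induction and cancellation, $N_1^{\le t}\simeq N_2^{\le t}$ for all $t$.

The sets of such isomorphisms are torsors under algebraic groups, so they satisfy the Mittag-Leffler condition. Choose a compatible sequence and pass to the homotopy colimit.
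\end{proof}

\section{Hilbert and Quot Schemes}

\subsection{}
We can now compare the two theories.

\begin{thm}\label{thm:modules}
For every configuration $C$, the complexes $N^{\rm Q}(C)$ and $N^{\rm H}(C)$ are Hodge--Tate, and $N^{\rm Q}(C)\sim N^{\rm H}(C)$ as complexes of $(A_C,A_n)$-bimodules.
\end{thm}

\begin{proof}
Let $\kappa(C)$ be the number of infinitely near points, including the origin, at which the reduced total transform of $|C|\cup L$ does not have normal crossings. It is finite by embedded resolution. We induct on $\kappa$, allowing all ranks at once.

If $\kappa=0$, then $C$ has one member, and $|C|$ is smooth and transverse to $L$. For a branch, $N(C)=A_1$ in both theories. For a probe of rank $n$ reached by $j$ blowups, \eqref{eq:blowup} gives $N(C)\sim\nabla_n^j$ in both.

Suppose that $\kappa>0$. Let $C^+$ be $C$ together with the probe of rank $m$ from \S\ref{subsec:situations}(b), whose curve is $x=y^d$. Fix $d>n$, independent of $m$, so large that $C^+$ is a configuration and this curve behaves exactly like $L$ throughout the resolution of $|C|\cup L$. By \eqref{eq:compose} and Propositions \ref{prop:generation} and \ref{prop:axis},
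\begin{equation}\label{eq:plus}
\bar N(C^+)\sim\nabla_m^d\bigl(N(C)\otimes_{A_n}F_{n,m}\bigr).
\end{equation}

Now compute $\bar N(C^+)$ with a generic axis, and blow up the origin. Since the new curve has taken the place of $L$, the resulting configurations satisfy $\sum_\alpha\kappa(C^+_\alpha)=\kappa(C)-1$. By induction and \eqref{eq:blowup}, the two versions of $\bar N(C^+)$ are Hodge--Tate, and isomorphic up to shift over $A_C\otimes A_m$.

As $\nabla_m$ is invertible, \eqref{eq:plus} and Proposition \ref{prop:reflect} give $N^{\rm Q}(C)\sim N^{\rm H}(C)$. The last assertion of that proposition shows that the summands with $k\ne k'$ vanish.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{subsec:proofmain}
Let $C$ consist of the branches of $R$, so that $E=S$ and $A_C=\C[z_1,w_1,\dots,z_b,w_b]$. We take the Koszul complex of $w_1,\dots,w_b$ on both sides of Theorem \ref{thm:modules}.

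In theory Q, the complex $N(C)$ consists of the $\mathbb G_m^b$-equivariant chains on $\coprod_\ell\cQ^\ell_{(1^n)}$, and the $w_i$ are the equivariant parameters. So we obtain the ordinary chains.

In theory H, consider the stack $\fY$ of one branch. The divisor on which $\lambda$ kills $\varpi^{-1}E$ is isomorphic to $\fY$ over $\fX$. By \eqref{eq:yoneda}, pushforward from this divisor is composition with an element of $A_1$. By the proof of Proposition \ref{prop:algebra}, this element is $\pm w$. The complement of the divisor is a point, since $\C[\![\varpi]\!]^\times$ acts simply transitively on the remaining functionals. So by excision,
\begin{equation}\label{eq:costalk}
\Hom(\cS_C,\cG)\otimes_{\C[w_1,\dots,w_b]}\C\simeq\cG_{\lambda_0}
\quad\text{for all }\cG,\quad\text{where }\lambda_0=\textstyle\sum_i\mathrm{Res}(-\,d\varpi_i).
\end{equation}
The largest $R$-submodule of $K$ killed by $\lambda_0$ is Rosenlicht's dualizing module. It is isomorphic to $R$, because $R$ is Gorenstein. So we obtain the chains on $\coprod_\ell\cH^\ell_{(1^n)}$, with $\ell$ shifted by $\delta$.

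By \eqref{eq:bidegree} and duality, we get the desired $S_n$-equivariant isomorphisms up to a uniform shift of $(c,k)$ that preserves $i-2k$. On both sides, the least value of $k$ is $0$, and the group with $i=k=0$ is nonzero exactly when $c\ge0$. So the shift is zero. Taking $S_\nu$-invariants gives the result for every $\nu$.\qed

\subsection{Proof of Corollary \ref{cor:fat}}
For $t\gg0$, the germ $\prod_i\prod_{j=1}^{a_i}f_i(x,y-jx^t)=0$ is reduced. Modulo $x^t$, its equation is $\prod_if_i^{a_i}$, and its normalization is $\bigoplus_i\C[\![\varpi_i]\!]^{a_i}$ as a $\C[\![x,y]\!]$-module. Any quotient of length at most $t$ is killed by $x^t$. So the Hilbert and Quot schemes agree in these colengths, and Theorem \ref{thm:main} applies.\qed

\section{The Gap and Perverse Filtrations}

\subsection{}
In this section we prove Theorem \ref{thm:perverse}. Keep $C$ as in \S\ref{subsec:proofmain}. Make $\C[z]$ an $A_C$-module by $z_i\mapsto z$ and $w_i\mapsto0$, and put
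\[
\mathbf N=\C[z]\otimes_{A_C}\bar N(C).
\]
We identify this complex geometrically in each theory.

\begin{lem}\label{lem:gap}
In grading $\ell=c$, the homology of $\mathbf N^{\rm Q}$ is $\gr^\W\rH_*(\Pic_{\le c}/\Gamma)$. The action of $z$ is induced by the inclusions of these varieties.
\end{lem}

\begin{proof}
Setting the $w_i$ to zero gives the chains on $\coprod_\ell\cQ^\ell$, where $z_i$ acts by $M\mapsto\varpi_iM$. So the part of $\mathbf N^{\rm Q}$ in grading $c$ is the homotopy colimit of the chains on the $\cQ^\ell$ with $\ell\le c$, along monomials in the $\varpi_i$. It maps to the chains on $\Pic_{\le c}/\Gamma$, compatibly with $z$.

The cone of $z$ is the Koszul complex of $z_1,\dots,z_b$. By Mayer--Vietoris, in grading $c$ this computes the homology of $\cQ^c$ relative to $\bigcup_i\varpi_i\cQ^{c-1}$. The complement of that union is $\{M\in\cQ^c\mid SM=S\}$, which maps isomorphically to $\Pic(c)/\Gamma$ \cite[\S2]{KT}. Now induct on $c$.
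\end{proof}

\subsection{}
Let $X$ be an integral rational projective curve whose only singularity is $R$. Choose a smooth point $\infty$ and put $X^\circ=X\setminus\{\infty\}$. Let $t$ be a coordinate on the normalization $\Aff^1$ of $X^\circ$, and let $p_1,\dots,p_b$ be the points over the singularity.

\begin{lem}\label{lem:global}
In grading $\ell=j-\delta$, the homology of $\mathbf N^{\rm H}$ is $\gr^\W\rH_*(X^{\circ[j]})$. The action of $z$ is induced by adding a fixed smooth point.
\end{lem}

\begin{proof}
Let $V$ be the ind-scheme of functions $g\in\C[t,\prod_i(t-p_i)^{-1}]$ with leading coefficient $1$ at infinity. Each $g$ defines a functional $\lambda_g=\sum_i\mathrm{Res}_{p_i}(-\,g\,dt)$ on $K$. Let $\Gamma'$ be the group generated by the $t-p_i$. It acts on both $V$ and $K$, so we get a map $V/\Gamma'\to\fX_C^{\rm H}$. Let $\Phi(\cG)$ be the complex of derived $\Gamma'$-coinvariants of $\varinjlim\mathrm R\Gamma_{\rm cpt}(V',\cG|_{V'})$, where $V'$ runs over the finite-dimensional closed pieces of $V$. We grade it by $\ell+\deg g$. The functor $\Phi$ preserves colimits and is linear over $\mathsf D(\mathrm{pt})$.

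The complex $\Phi(\phi_C^!\bar\cS_n)$ computes the ordinary homology of the space of pairs $(g,M)$ with $\lambda_g(M)=0$, modulo $\Gamma'$. Extend $M$ to a sheaf on $X^\circ$ that is trivial away from the singularity. Multiplication by $g\,dt$ embeds this sheaf in $\omega_{X^\circ}$, with colength $\ell+\deg g+\delta$. In each grading, the resulting map to $X^{\circ[j]}$ is the base change, along the Abel--Jacobi map, of the map from $\Pic/\Gamma'$ to the compactified Jacobian of $X$. That map is a finite universal homeomorphism \cite{La}. So $\Phi(\phi_C^!\bar\cS_n)$ computes the homology of $\coprod_jX^{\circ[j]}$.

In the same way, $\Phi(\cS_C)$ computes the homology of $\coprod_j\Sym^j\Aff^1$. This is $\C[z]$, where $z_i$ adds the point $p_i$, and $w_i$ acts by zero for degree reasons.

Consider the counit $\cS_C\otimes_{\End(\cS_C)}\Hom(\cS_C,\cG)\to\cG$. The excision argument for \eqref{eq:costalk} shows that the costalk at $\lambda_0$ is corepresented by an object of $\langle\cS_C\rangle$. So the counit is an isomorphism on that costalk. Stratify $V'$ by the orders of $g$ at the $p_i$. On each stratum, the family $(K,\lambda_g)$ is isomorphic to the constant family $(K,\lambda_0)$. Hence the counit is an isomorphism on every $V'$. Applying $\Phi$ and $\gr^\W$ identifies $\Phi(\phi_C^!\bar\cS_n)$ with $\mathbf N^{\rm H}$.

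Finally, for $p$ distinct from the $p_i$, multiplication by $t-p$ defines an endomorphism of the functor $\Phi$. On Hilbert schemes it adds the point $p$, and on $\Phi(\cS_C)$ it is $z$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:perverse}}
We use two published results. First, the Macdonald formula \cite{MY,MS} gives an isomorphism, compatible with weights,
\[
\rH^i(X^{[j]})\simeq\bigoplus_{\substack{a,e\ge0\\a+e\le j}}\gr_a^{\mathsf P}\rH^{i-2e}(\Pic/\Gamma)(-e).
\]
Here $\rH^*(\Pic/\Gamma)$ is identified with the cohomology of the compactified Jacobian as in \cite[Thm.\ 3.11]{MY}. Second, Rennemo \cite{Re} shows that $\bigoplus_j\rH_*(X^{[j]})$ is a sum of Fock modules for two commuting Weyl algebras. Pushforward along the map $X^{[j-1]}\to X^{[j]}$ that adds a smooth point is a creation operator, hence injective. Gysin pullback along it is an annihilation operator, hence surjective.

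Apply the surjectivity to the divisor $X^{[j-1]}+\infty$, whose complement is $X^{\circ[j]}$. Locally, this pair is the product of a smooth pair with another space, so we get exact Gysin sequences
\[
0\to\rH_i(X^{\circ[j]})\to\rH_i(X^{[j]})\to\rH_{i-2}(X^{[j-1]})(1)\to0.
\]
It follows that adding a point is injective on $\bigoplus_j\rH_*(X^{\circ[j]})$, and that
\begin{equation}\label{eq:affine}
\dim\gr^\W_{2k}\rH^i(X^{\circ[j]})=\sum_{a\le j}\dim\gr_a^{\mathsf P}\gr^\W_{2k}\rH^i(\Pic/\Gamma).
\end{equation}

By Theorem \ref{thm:modules}, $\mathbf N^{\rm Q}$ and $\mathbf N^{\rm H}$ are Hodge--Tate and isomorphic over $\C[z]$, with the shift found in \S\ref{subsec:proofmain}. Lemmas \ref{lem:gap} and \ref{lem:global} turn this into isomorphisms
\[
\gr^\W_{2k}\rH^i(\Pic_{\le c}/\Gamma)\simeq\gr^\W_{2k}\rH^i(X^{\circ[c+k]}),
\]
compatible with the restriction maps from $c+1$ to $c$. These maps are surjective on the right, hence on the left. Since $\Pic_{\le\delta}=\Pic$, this proves the first sentence of the theorem. The long exact sequence of a pair then identifies $\gr_{\mathsf Q}^c\rH^i(\Pic/\Gamma)$ with $\rH^i_{\rm cpt}(\Pic(c)/\Gamma)$. Subtracting \eqref{eq:affine} for $j=c+k-1$ from \eqref{eq:affine} for $j=c+k$ gives the remaining isomorphism.\qed

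\end{document}
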